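\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{expl}{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z} \def\R{\mathbb R} \def\C{\mathbb C} \def\HH{\mathbb H^2}
\def\GG{\mathcal G} \def\LL{\mathcal L} \def\ZZ{\mathcal Z}
\def\St{{\rm St}} \def\End{{\rm End}} \def\id{{\rm id}} \def\UU{{\rm U}}

\title{Linearity of triangle Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an Artin group on three generators embeds in a finite dimensional unitary group as soon as one of its labels is at least $12$.
So, all but finitely many Artin groups on three generators are linear.
This applies in particular to the groups with labels $(2,3,m)$, $m\ge12$.
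We show that certain convex polygons of the hyperbolic plane determine virtual retracts of the Artin group, we cut a finite index subgroup along these retracts, and we reassemble the pieces by bending unitary representations.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Braid groups were shown to be linear by Bigelow \cite{Bigel1} and Krammer \cite{Kramm1}, and Cohen--Wales \cite{CohWal1} and Digne \cite{Digne1} extended this theorem to the Artin groups of spherical type.
Right-angled Artin groups are linear by Humphries \cite{Humph1}.
Whether every Artin group is linear is a long-standing question, and it already arises for three generators.

For two letters $s,t$ and an integer $n\ge2$ we write $(s,t)_n$ for the alternating word $sts\cdots$ with $n$ letters.
Let $2\le p\le q\le m\le\infty$.
The \emph{triangle Artin group} with \emph{labels} $p,q,m$ is
\[
A_{p,q,m}=\langle a,b,c\mid (a,c)_p=(c,a)_p\,,\ (a,b)_q=(b,a)_q\,,\ (b,c)_m=(c,b)_m\rangle\,,
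\]
where an infinite label gives no relation.
Adding the relations $a^2=b^2=c^2=1$ gives the Coxeter group $W_{p,q,m}$.
If the labels are finite, then $W_{p,q,m}$ is generated by the reflections in the sides of a spherical, Euclidean or hyperbolic triangle.
The spherical case is covered by the above results, and $A_{3,3,3}$ and $A_{2,4,4}$ are linear because they embed in braid groups (see Allcock \cite{Allco1}).

In the hyperbolic case $A_{p,q,m}$ is not cocompactly cubulated, by Huang--Jankiewicz--Przytycki \cite{HuJaPr1}.
The work closest to ours is that of Jankiewicz \cite{Janki1,Janki2}, who split these groups as graphs of free groups when $(p,q)\neq(2,3)$ and deduced that many of them are residually finite.
The groups $A_{2,3,m}$ behave differently: by Wu--Ye \cite{WuYe1} they have no such splitting when $m$ is odd.
We know of no earlier proof of linearity for any $A_{2,3,m}$ with $7\le m<\infty$, and this family is our main concern.
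Our proof treats all the values of $p$ and $q$ at once.
We show that $A_{p,q,m}$ embeds in a unitary group $\UU(N)$ whenever $m\ge12$ (see Theorem \ref{thm5_1}).
Thus all but finitely many triangle Artin groups are linear (see Corollary \ref{corl5_3}).

We say that a group is \emph{unitarizable} if it embeds in some $\UU(N)$, and that a subgroup of a group $G$ is a \emph{virtual retract} if it is a retract of a finite index subgroup of $G$.
In Section \ref{sec2} we prove that a group acting on a tree is unitarizable if its vertex stabilizers are unitarizable and all its stabilizers are virtual retracts (see Theorem \ref{thm2_1}).
The proof uses bending by a transcendental parameter, an idea which goes back to Shalen \cite{Shale1}.
Closely related criteria for amalgams are due to Douba--Tsouvalas \cite{DouTso1}.

In Section \ref{sec3} we attach a group $G(P,H)$ to a convex polygon $P$ with small corners and a group $H$ acting cocompactly on it, and we show that $G(P,H)$ is a virtual retract of $A_{p,q,m}$ (see Theorem \ref{thm3_2}).
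This is the heart of the paper.
We forget the walls that miss $P$, as in the retractions onto parabolic subgroups of Charney--Paris \cite{ChaPar1}, and we close up the other walls in a finite cover, in the spirit of the canonical completion of Haglund--Wise \cite{HagWis1}.
Forgetting walls creates an unwanted relation at each corner of $P$.
We remove it by keeping one more wall through the corner, and the inequality $m\ge12$ provides the room for this wall.
In Section \ref{sec4} we treat by hand the group of one compact polygon, called a flower (see Theorem \ref{thm4_2}).
In Section \ref{sec5} we cut the plane into pieces of flowers and we conclude.

Let us stress what is not proved here.
The triples with $m\le11$ are not covered, and in particular we do not know whether $A_{2,3,m}$ is linear for $7\le m\le11$.
Moreover, our representations have transcendental entries, and we give no bound on their dimension.

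\section{Unitarizable groups acting on trees}\label{sec2}

All the representations are finite dimensional.
Finitely generated free groups are unitarizable, and the class of unitarizable groups is closed under subgroups, finite direct products and, by induction of representations, finite index overgroups.

\begin{thm}\label{thm2_1}
Let $G$ be a countable group acting on a tree $T$ without inversion and with finitely many orbits of edges.
Suppose that the vertex stabilizers are unitarizable and that the vertex and edge stabilizers are virtual retracts of $G$.
Then $G$ is unitarizable.
\end{thm}

\begin{proof}
We replace $T$ with its barycentric subdivision, which preserves the hypotheses.
For an oriented edge $e$ we denote by $\bar e$ the reverse edge, and we set $\varepsilon(e)=1$ if $e$ starts at an old vertex and $\varepsilon(e)=-1$ otherwise.
Note that, if two unoriented edges share a vertex $v$ and $g\in G$ sends one to the other, then $g$ fixes $v$.

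{\it Claim 1.}
There exist a unitary representation $\rho:G\to\UU(V)$, injective on each vertex stabilizer, and unit vectors $\xi_e=\xi_{\bar e}\in V$ such that $\rho(g)\xi_e=\xi_{ge}$ for all $g\in G$, and $\xi_e\neq\xi_f$ for distinct adjacent unoriented edges $e,f$.

{\it Proof of Claim 1.}
For each orbit of vertices we compose a virtual retraction onto a stabilizer $G_v$ with a faithful unitary representation of $G_v$, and we induce to $G$.
The direct sum $\rho_0:G\to\UU(V_0)$ of these representations is injective on each vertex stabilizer.

Let $e$ be an edge and let $r:G'\to G_e$ be a retraction, where $G'$ has finite index in $G$.
The formula $g\cdot X=\rho_0(g)\,X\,\rho_0(r(g))^{-1}$ defines a unitary representation of $G'$ on $\End(V_0)$.
Let $V_e$ be the induced representation of $G$, and let $\xi_e$ be the normalized identity matrix in the summand of the trivial coset.
This vector is fixed by $G_e$.
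Let $v$ be an endpoint of $e$ and let $g\in G_v$ fix $\xi_e$.
Then $g\in G'$ and $\rho_0(g)=\rho_0(r(g))$.
Both $g$ and $r(g)$ lie in $G_v$, hence $g=r(g)\in G_e$.
We take for $V$ the orthogonal sum of $V_0$ and of one space $V_e$ for each orbit of unoriented edges, and we define the other vectors by equivariance.
This completes the proof of Claim 1.

We extend $\rho$ trivially to $V\oplus\C$ and we set $\eta_e=\frac1{\sqrt2}(\xi_e,\varepsilon(e))$.
If $f$ starts where $e$ ends, then
\begin{equation}\label{eq2_1}
\langle\eta_e,\eta_f\rangle=\tfrac12(\langle\xi_e,\xi_f\rangle-1)\,,
\end{equation}
and this number vanishes if and only if $f=\bar e$.
Let $\pi_e$ be the orthogonal projection onto $\C\eta_e$.
For $t\in\C$, $|t|=1$, we set
\[
u_e=t\,\pi_e+t^{-1}\pi_{\bar e}+(\id-\pi_e-\pi_{\bar e})\,.
\]
This operator is unitary, $u_{\bar e}=u_e^{-1}$, and $u_{ge}=\rho(g)u_e\rho(g)^{-1}$.
Fix a vertex $o$.
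For $g\in G$ we choose a path $e_1,\dots,e_n$ from $o$ to $go$ and we set
\[
\rho_t(g)=u_{e_1}\cdots u_{e_n}\,\rho(g)\,.
\]
This does not depend on the path, since $T$ is a tree, and it follows that $\rho_t$ is a unitary representation of $G$.
It agrees with $\rho$ on $G_o$.
Let $g\notin G_o$ and take the reduced path.
Then $\rho_t(g)$ is a Laurent polynomial in $t$ whose coefficient of $t^n$ is $\pi_{e_1}\cdots\pi_{e_n}\rho(g)$, which is nonzero by Equation (\ref{eq2_1}).
So, $\rho_t(g)=\id$ for only finitely many $t$.
Since $G$ is countable, some $\rho_t$ is injective.
\end{proof}

\begin{corl}\label{corl2_2}
Let $G=G_1*_{G_0}G_2$, where $G_1$ and $G_2$ are countable and unitarizable, and $G_0$ is a retract of both.
Then $G$ is unitarizable.
\end{corl}

\begin{proof}
The groups $G_0$, $G_1$ and $G_2$ are retracts of $G$, so Theorem \ref{thm2_1} applies to the Bass--Serre tree.
\end{proof}

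\section{The groups $G(P,H)$}\label{sec3}

From now on, unless otherwise stated, we assume that $q\ge3$ and $12\le m<\infty$, and we set $A=A_{p,q,m}$ and $W=W_{p,q,m}$.
The group $W$ acts on the hyperbolic plane $\HH$.
The axes of its reflections are called \emph{walls}, and they cut $\HH$ into closed triangles called \emph{chambers}.
Each edge has a type $a$, $b$ or $c$, and each vertex has a type $\{a,c\}$, $\{a,b\}$ or $\{b,c\}$ and a corresponding label $p$, $q$ or $m$.
The vertices of type $\{b,c\}$ are called \emph{major} and the other ones are called \emph{minor}.
The \emph{star} $\St(y)$ of a vertex $y$ is the union of the chambers containing $y$.
We fix a torsion free, orientation preserving, finite index subgroup $\Lambda$ of $W$, and we denote by $\Sigma$ the closed surface $\HH/\Lambda$.

For $O\subset\HH$ we set
\[
\Omega(O)=T\HH|_O\setminus\bigcup_{\ell}T\ell\,,
\]
where $\ell$ ranges over the walls.
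In the Klein model this is the part of the complement of a complexified line arrangement whose real part lies in $O$.
The Tits cone of $W$ has interior $\HH\times\R_{>0}$, and the exponential map identifies $\Omega(\HH)$ with $(\HH\times\HH)\setminus\bigcup_\ell(\ell\times\ell)$.
So, the usual description of $A$ as a fundamental group takes the following form.

\begin{thm}[Van der Lek \cite{Lek1}]\label{thm3_1}
The action of $W$ on $\Omega(\HH)$ is free and proper, and $\pi_1(\Omega(\HH)/W)=A$.
\end{thm}

\begin{defin}
An \emph{admissible polygon} is a nonempty convex union of chambers, $P$, such that each minor vertex of $\partial P$ lies in at most $2$ chambers of $P$ and each major vertex of $\partial P$ lies in at most $6$ chambers of $P$.
An \emph{admissible pair} $(P,H)$ consists of an admissible polygon $P$ and a subgroup $H$ of $\Lambda$ which preserves $P$ with $P/H$ compact.
We denote by $P^\circ$ the interior of $P$ and we set
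\[
G(P,H)=\pi_1(\Omega(P^\circ)/H)\,.
\]
\end{defin}

Note that the intersection of two admissible polygons having a chamber in common is admissible.

\begin{expl}
The pair $(\HH,\Lambda)$ is admissible and $G(\HH,\Lambda)$ has finite index in $A$.
If $y$ is a vertex with label $n$, then $(\St(y),1)$ is admissible, and $G(\St(y),1)$ is the fundamental group of the complement of $n$ concurrent lines in $\C^2$, that is, a pure dihedral Artin group.
It is isomorphic to $F_{n-1}\times\Z$.
For each wall $\ell$ through $y$, the \emph{linking number with $\ell$} is a homomorphism from this group to $\Z$ which sends the meridians of $\ell$ to $1$ and the meridians of the other walls to $0$.
\end{expl}

\begin{thm}\label{thm3_2}
Let $(P,H)$ be an admissible pair.
Then the natural homomorphism $G(P,H)\to A$ is injective and its image is a virtual retract of $A$.
\end{thm}

The proof uses the following result on surfaces.
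See also Long--Reid \cite{LonRei1} for the second part.

\begin{thm}[Scott \cite{Scott1}]\label{thm3_3}
Let $S\to\Sigma$ be a connected covering with $\pi_1(S)$ finitely generated.
\begin{itemize}
\item[(1)]
$\pi_1(S)$ is an intersection of finite index subgroups of $\Lambda$, and each compact subset of $S$ embeds in an intermediate finite cover of $\Sigma$.
\item[(2)]
$\pi_1(S)$ is a virtual retract of $\Lambda$.
\end{itemize}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm3_2}]
We can assume that $P\neq\HH$.
Let $v$ be a major vertex of $\partial P$.
We number counterclockwise the $2m$ half-walls issuing from $v$ so that, near $v$, the polygon $P$ is the sector between the half-walls $0$ and $k$, where $1\le k\le6$.
The \emph{auxiliary wall} at $v$ is the union of the half-walls $9$ and $m+9$.
By convexity it meets $P$ only in $v$.
We say that a wall is \emph{kept} if it meets $P^\circ$ or it is auxiliary.
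The set of kept walls is a finite union of $H$-orbits.

{\it Claim 1.}
Two distinct kept walls do not meet outside $P$.

{\it Proof of Claim 1.}
For this proof we change the metric.
We make each chamber a Euclidean triangle with angles $\pi/2$, $\pi/3$ and $\pi/6$ at its vertices of types $\{a,c\}$, $\{a,b\}$ and $\{b,c\}$, respectively.
All the cone angles are at least $2\pi$, hence the plane is CAT(0) and the walls are geodesics (see Bridson--Haefliger \cite[Chapter II.5]{BriHae1}).
The polygon $P$ is an intersection of half-planes bounded by walls, so it remains convex.

Let $\ell$ be a kept wall.
Each component of $\ell\setminus P$ is a ray $R$ issuing from a vertex $v$ of $\partial P$.
We check that $R$ makes an angle at least $\pi/2$ with each direction at $v$ pointing into $P$.
If $v$ is minor, then $v$ lies in two chambers of $P$ and $\ell$ separates them, so the angle is at least $(p-1)\pi/2$ or $(q-1)\pi/3$, according to the type of $v$.
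If $v$ is major, then the number of $R$ is $9$, or $m+9$, or lies between $m+1$ and $m+5$.
Since $m\ge12$, it lies between $k+3$ and $2m-3$, so the angle is at least $3\cdot\pi/6$.
It follows that $v$ is the point of $P$ nearest to each point of $R$.
Thus, if two such rays meet, then they have the same origin, and they lie in the same wall.
This completes the proof of Claim 1.

We set $\hat P=P/H$ and $G=G(P,H)$.

{\it Claim 2.}
There exist a covering $S\to\Sigma$ containing $\hat P$ and a finite set $\LL$ of closed geodesics of $S$, images of walls, with the following properties.
\begin{itemize}
\item[(a)]
Near $\hat P$ the geodesics of $\LL$ coincide with the images of the kept walls.
\item[(b)]
Outside $\hat P$ they form a finite union of pairwise disjoint simple arcs.
\item[(c)]
If $X$ is the union of $\hat P$ and these arcs, then $\pi_1(X)\to\pi_1(S)$ is an isomorphism.
\end{itemize}

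{\it Proof of Claim 2.}
Let $\ell$ be a kept wall.
If $\ell\cap P$ is unbounded, then two of its edges lie in the same $H$-orbit, so $\ell$ is preserved by a nontrivial element of $H$.
In this case $\ell\subset P$, and the image of $\ell$ is a closed geodesic of $\hat P$.
Otherwise the stabilizer of $\ell$ in $H$ is trivial and $\ell\setminus P$ consists of two rays.
By Claim 1 the images in $\HH/H$ of all these rays are finitely many disjoint simple rays.

Since $P$ is convex, the endpoints at infinity of the rays are not in the closure of $P$, hence they lie in the domain of discontinuity of $H$.
Distinct walls have distinct endpoints, because they are axes of elements of the discrete group $\Lambda$.
So, far enough along each ray of $\HH/H$, we can choose an embedded half-plane containing the end of the ray and bounded by a perpendicular geodesic, in such a way that these half-planes are at positive distance from each other, from $\hat P$, and from the other rays.
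We can also require that, for each wall $\ell$ as above, the distance along $\ell$ between its two perpendiculars is the translation length of an element $\lambda_\ell\in\Lambda$ with axis $\ell$.
We remove the open half-planes and we glue the two perpendiculars of $\ell$ by $\lambda_\ell$.
The result is a complete hyperbolic surface $S$ with a local isometry to $\Sigma$, hence a covering.
Properties (a) and (b) hold by construction.
Each gluing adds a free factor $\Z$ to the fundamental group, carried by the corresponding arc, which gives (c).
This completes the proof of Claim 2.

Let $U$ be a compact regular neighborhood of $X$ in $S$.
For a subset $O$ of $U$, or of a surface containing $U$, we denote by $\Omega_\LL(O)$ the set of tangent vectors based in $O$ that are tangent to no geodesic of $\LL$.
All the walls meeting $P^\circ$ are kept, so $\pi_1(\Omega_\LL(\hat P^\circ))=G$.
Let $BG$ be a classifying space for $G$.

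{\it Claim 3.}
There exists a map $f:\Omega_\LL(U)\to BG$ whose restriction to $\Omega_\LL(\hat P^\circ)$ induces the identity of $G$.

{\it Proof of Claim 3.}
No kept wall contains an edge of $\partial P$, and at most one kept wall passes through a minor vertex of $\partial P$.
So, up to collars, $U$ is obtained from $\hat P^\circ$ by adding a small disc around each major vertex of the boundary, and then a band around each arc.

Let $v$ be a major vertex of the boundary and let $k$ be as above.
There are $k$ kept walls through $v$, namely the $k-1$ walls that enter $P^\circ$ and the auxiliary wall.
Take linear coordinates $(x,y)$ at $v$ in which the auxiliary wall is $x=0$ and the sector of $P^\circ$ lies in $x>0$.
The map $(x,y)\mapsto(x,y/x)$ identifies the complement of the $k$ complexified lines with $\C^*\times(\C\setminus\{k-1\text{ points}\})$, and the part lying over the sector is homotopy equivalent to the fiber $x=1$.
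Thus the group over the sector is $F_{k-1}$ and the group over the disc is $F_{k-1}\times\Z$.
The latter retracts onto the former, so, by Van Kampen's theorem, the identity of $G$ extends over the discs.

Over a band the space $\Omega_\LL$ is homotopy equivalent to a cylinder, attached along two meridians of the same wall $\ell$.
These meridians are freely homotopic in the part already constructed, by sliding along $T\ell$ over a neighborhood of $\ell\cap P$, since the other $T\ell'$ meet $T\ell$ in isolated points.
The orientations agree because the surface is oriented.
So, the map extends over the bands.
This completes the proof of Claim 3.

The boundary $\partial U$ is disjoint from $\LL$, and we view it in $\Omega_\LL(U)$ via the zero section.

{\it Claim 4.}
The class of $\partial U$ in $H_1(\Omega_\LL(U))$ is zero.

{\it Proof of Claim 4.}
This class vanishes in $H_1(U)$, hence it is of the form $\sum_{\ell\in\LL}n_\ell\,\mu_\ell$, where $\mu_\ell$ is a meridian of $\ell$.
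Orient $\ell\in\LL$.
The vectors based on $\ell$ and pointing to its left form a properly immersed cooriented hypersurface of $\Omega_\LL(U)$.
Its intersection number with $\mu_{\ell'}$ is $\pm1$ if $\ell'=\ell$ and $0$ otherwise, and it is disjoint from $\partial U$.
So, $n_\ell=0$.
This completes the proof of Claim 4.

By Claim 4 the product of the elements of $G$ represented by the components of $f(\partial U)$ is a product of commutators, say $g_0$ of them.
Hence $f|_{\partial U}$ extends over each compact connected oriented surface of genus at least $g_0$ with boundary $-\partial U$.

By Theorem \ref{thm3_3} there is an intermediate finite cover $S\to\Sigma_1\to\Sigma$ in which $U$ embeds and such that $\pi_1(U)=\pi_1(S)$ is a retract of $\pi_1(\Sigma_1)$.
Its degree can be taken as large as we want, because the free group $\pi_1(S)$ has infinite index in $\Lambda$.
Let $U'$ be the closure of $\Sigma_1\setminus U$.
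The map $H_1(U)\to H_1(\Sigma_1)$ is injective, so the boundary of each component of $U'$ is null-homologous in the connected surface $U$, and therefore it is the whole of $\partial U$.
Thus $U'$ is connected, and its genus is at least $g_0$ if the degree is large.
Since $\Omega_\LL(U')$ is the whole tangent bundle of $U'$, it follows that $f$ extends to $\Omega_\LL(\Sigma_1)$, up to homotopy.

Let $\Lambda_1=\pi_1(\Sigma_1)$.
The geodesics of $\LL$ are images of walls, so we have inclusions
\[
\Omega(P^\circ)/H\subset\Omega(\HH)/\Lambda_1\subset\Omega_\LL(\Sigma_1)\,.
\]
Composing with $f$ we get a left inverse of $G\to G(\HH,\Lambda_1)$, and $G(\HH,\Lambda_1)$ has finite index in $A$.
\end{proof}

\section{Strips and flowers}\label{sec4}

Let $\GG$ be the planar graph formed by the minor vertices and the edges of type $a$.
A vertex of $\GG$ with label $n$ has degree $n$, and the labels $p$ and $q$ alternate along each path.
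Each face of $\GG$ contains one major vertex and is bounded by a circuit of length $2m$.
A \emph{zigzag} is a bi-infinite path of $\GG$ without backtracking which, at the successive vertices of degree at least $3$, takes alternately the leftmost edge and the rightmost edge.
The union of the stars of the vertices of a zigzag is called a \emph{strip}.
The union of the stars of the vertices of the circuit around a major vertex $v$ is called the \emph{flower} of $v$.

\begin{lem}\label{lem4_1}
Strips and flowers are admissible polygons, in which the stars of two non-consecutive vertices of the zigzag or circuit share no chamber.
A strip is homeomorphic to $\R\times[0,1]$ and its interior vertices are those of its zigzag.
The interior vertices of the flower of $v$ are $v$ and those of the circuit.
\end{lem}

\begin{proof}
Take abstract copies of the stars and glue consecutive ones along their two common chambers.
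We get a complete hyperbolic surface, homeomorphic to $\R\times[0,1]$ or to a disc, with the stated interior vertices.
A minor vertex of its boundary lies in $2$ chambers.
A major vertex of its boundary lies in $d+2$ chambers, where $d$ is the number of consecutive edges of the path that run along the corresponding face.
Since $q\ge3$, we have $d\le4$ for a zigzag and $d\le2$ for a circuit.
So, all the boundary angles are at most $\pi$.
A complete simply connected hyperbolic surface with locally convex boundary develops injectively onto a convex subset of $\HH$, which proves the lemma.
\end{proof}

The complement of a strip has two components.
The union of the strip with one of them is called a \emph{side} of the strip.
It is again an admissible polygon.

\begin{thm}\label{thm4_2}
Let $Q$ be a flower.
Then $G(Q,1)$ is unitarizable.
\end{thm}

\begin{proof}
We start by writing a presentation.
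Let $v$ be the center of $Q$.
Let $C_j$ be the chambers around $v$ and $y_j$ the vertices of the circuit, indexed $2m$-periodically by $j\in\Z$, so that $C_{j-1}\cap C_j$ is the edge $[v,y_j]$.
Let $s_j\in\{b,c\}$ be the type of this edge.
We cover $Q^\circ$ by the open stars of its interior vertices and we use the complex of Salvetti \cite{Salve1} over each star.
By Van Kampen's theorem, $G(Q,1)$ is the fundamental group of the following $2$-complex.
The vertices are the chambers of $Q$.
There is an edge labeled $s$ from $C$ to $C'$ whenever $C\cap C'$ is an edge of type $s$.
For each interior vertex and each chamber containing it, there is a $2$-cell along which one reads the corresponding Artin relation.

We take $C_0$ as base point and we join it to $C_j$ by the path $s_1\cdots s_j$.
Let $D$ be the group of the star of $v$, and let $L_j$ be the group of the star of $y_j$, based at $C_{j-1}$.
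Let $x_j$ be the loop $s_j^2$ at $C_{j-1}$ and let $\alpha_j$ be the loop $a^2$ at $C_j$.
Set $\Delta=s_1\cdots s_m$ and $z=\Delta^2=s_1\cdots s_{2m}$.
Since $\Delta s_{m+j}\Delta^{-1}=s_j$, we have $x_{j+m}=x_j$, and
\[
D=\langle x_1,\dots,x_m\mid z=x_m\cdots x_2x_1\text{ is central}\rangle\,.
\]
The group $L_j$ contains the meridians $\alpha_{j-1}$, $x_j$ and $\alpha_j$.
If $y_j$ has label $2$, then $\alpha_{j-1}=\alpha_j$, and otherwise the three meridians belong to three distinct walls.
The complexes of $v$ and $y_j$ meet in the circle $x_j$, those of $y_j$ and $y_{j+1}$ meet in the circle $\alpha_j$, and by Lemma \ref{lem4_1} no other two meet.
So, $G(Q,1)$ is the quotient of $D*L_0*L_1*\cdots*L_{2m}$ obtained by identifying the elements having the same name, and by identifying $L_{2m}$ with $zL_0z^{-1}$.

For $i\le j$ we set
\[
E[i,j]=L_i*_{\langle\alpha_i\rangle}L_{i+1}*_{\langle\alpha_{i+1}\rangle}\cdots*_{\langle\alpha_{j-1}\rangle}L_j\,.
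\]
The total linking number retracts each of these groups onto each $\langle\alpha_k\rangle$ that it contains, hence, by Corollary \ref{corl2_2} and induction, $E[i,j]$ is unitarizable.
The linking number with the wall of $x_k$ retracts $L_k$ onto $\langle x_k\rangle$ and kills $\alpha_{k-1}$ and $\alpha_k$.
So, $x_i,\dots,x_j$ freely generate a subgroup $F[i,j]$ which is a retract of $E[i,j]$.
If $j-i<m$, then we identify $x_k$ with $x_{k+m}$ and we set
\[
K[i,j]=E[i,j]*_{F[i,j]}\big(F[i,j]\times\langle z\rangle\big)*_{F[i,j]}E[i+m,j+m]\,.
\]
This group is unitarizable, again by Corollary \ref{corl2_2}.

Let $K_1=K[0,6]$ and $K_2=K[6,m]$.
Let $K_0$ be the group obtained from $F(x_0,x_6,u)\times\langle z\rangle$, where $F(x_0,x_6,u)$ is free of rank $3$, by amalgamating $L_0$ and $L_m$ along $\langle x_0\rangle$, and $L_6$ and $L_{m+6}$ along $\langle x_6\rangle$.
We define $\iota_1:K_0\to K_1$ and $\iota_2:K_0\to K_2$ as follows.
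Both are the identity on $z$, $L_6$, $L_m$ and $L_{m+6}$.
The map $\iota_1$ is the identity on $L_0$, the map $\iota_2$ sends $L_0$ to $z^{-1}L_{2m}z$, and
\[
\iota_1(u)=x_5x_4\cdots x_1\,,\qquad\iota_2(u)=(x_mx_{m-1}\cdots x_6)^{-1}z\,.
\]
Comparing the presentations we see that $G(Q,1)$ is the pushout of $\iota_1$ and $\iota_2$.
By Corollary \ref{corl2_2} it remains to find left inverses of $\iota_1$ and $\iota_2$.

{\it Claim 1.}
Suppose that $j-i\ge6$.
Let $B$ be a group, let $w\in B$, and let $L_i\to B$ and $L_j\to B$ be two homomorphisms.
Then they extend to a homomorphism $\varphi:E[i,j]\to B$ such that $\varphi(x_{i+3})=w$ and $\varphi(x_k)=1$ for all the other $k$ with $i<k<j$.

{\it Proof of Claim 1.}
For $k=i+1$, and then for $k=i+2$, we send $g\in L_k$ to $\varphi(\alpha_{k-1})^{n(g)}$, where $n$ is the linking number with the wall of $\alpha_{k-1}$.
Then $\varphi(x_k)=1$, and $\varphi(\alpha_k)=1$ unless $y_k$ has label $2$.
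One of $y_{i+1}$ and $y_{i+2}$ has label $q\ge3$, hence $\varphi(\alpha_{i+2})=1$.
We define $\varphi$ on $L_{j-1}$ and $L_{j-2}$ symmetrically, so that $\varphi(\alpha_{j-3})=1$.
We send $g\in L_{i+3}$ to $w^{n(g)}$, where $n$ is now the linking number with the wall of $x_{i+3}$, and we send the remaining $L_k$ to $1$.
These homomorphisms agree on the elements $\alpha_k$.
This completes the proof of Claim 1.

Since $m\ge12$, Claim 1 applies to the four groups $E[i,j]$ occurring in $K_1$ and $K_2$.
We take $B=K_0$, we map $L_0$, $L_6$, $L_m$ and $L_{m+6}$ identically, and we map $L_{2m}$ to $zL_0z^{-1}$.
We take $w=u$ for $E[0,6]$ and $E[m,m+6]$, and $w=x_0^{-1}zu^{-1}x_6^{-1}$ for $E[6,m]$ and $E[m+6,2m]$.
In each case $x_k$ and $x_{k+m}$ have the same image, which commutes with $z$.
So, sending $z$ to $z$, we get homomorphisms $r_1:K_1\to K_0$ and $r_2:K_2\to K_0$.
We have $r_1(\iota_1(u))=u$ and
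\[
r_2(\iota_2(u))=(x_0\cdot x_0^{-1}zu^{-1}x_6^{-1}\cdot x_6)^{-1}z=u\,,
\]
and both compositions fix the other generators of $K_0$.
Thus $r_1\circ\iota_1=r_2\circ\iota_2=\id$.
\end{proof}

\section{Linearity}\label{sec5}

\begin{thm}\label{thm5_1}
Let $2\le p\le q\le m\le\infty$ with $m\ge12$.
Then $A_{p,q,m}$ embeds in $\UU(N)$ for some $N$.
\end{thm}

The proof of Theorem \ref{thm5_1} is an induction whose step is the following proposition, in which we keep the assumptions of Section \ref{sec3}.

\begin{prop}\label{prop5_2}
Let $(P,H)$ be an admissible pair, and let $(P_i)_{i\in I}$ be a locally finite $H$-equivariant family of admissible polygons contained in $P$.
Suppose that each point of $P^\circ$ lies in one or two of the $P_i^\circ$, and that no element of $H$ exchanges two distinct indices $i,j$ such that $P_i^\circ\cap P_j^\circ\neq\emptyset$.
Let $H_i$ be the stabilizer of $i$.
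If all the groups $G(P_i,H_i)$ are unitarizable, then $G(P,H)$ is unitarizable.
\end{prop}

\begin{proof}
By local finiteness and cocompactness there are finitely many orbits of indices and of overlapping pairs of indices, and the pairs $(P_i,H_i)$ and, for overlapping indices, $(P_i\cap P_j,H_i\cap H_j)$ are admissible.
Consider, in the universal cover of $\Omega(P^\circ)$, the components of the preimages of the sets $\Omega(P_i^\circ)$.
They form an open cover with no triple intersection.
Let $T$ be the graph having a vertex for each member of this cover and an edge for each component of an intersection of two members.
It is a tree, since the universal cover is simply connected.
The group $G(P,H)$ acts on $T$ without inversion and with finitely many orbits of edges, and the stabilizers are the conjugates of the images of the groups $G(P_i,H_i)$ and $G(P_i\cap P_j,H_i\cap H_j)$.
By Theorem \ref{thm3_2} these groups and $G(P,H)$ embed in $A$, and the stabilizers are virtual retracts of $A$, hence of $G(P,H)$.
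We conclude by Theorem \ref{thm2_1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm5_1}]
An Artin group on two generators is free or virtually of the form $F_n\times\Z$, hence it is unitarizable.
If $m=\infty$, then $A_{p,q,m}$ is the amalgam of two such groups over their retract $\langle a\rangle$, and Corollary \ref{corl2_2} applies.
If $q=2$, then $A_{p,q,m}$ is the direct product of such a group with $\Z$.
So, we can assume that $q\ge3$ and $m<\infty$.

{\it Claim 1.}
Let $(P,H)$ be an admissible pair such that, for each strip, $P$ is contained in one of its sides.
Then $G(P,H)$ is unitarizable.

{\it Proof of Claim 1.}
Observe first that, if an admissible polygon $P'$ lies in a flower $Q$, then $G(P',1)$ embeds in $G(Q,1)$ by Theorem \ref{thm3_2}, hence it is unitarizable by Theorem \ref{thm4_2}.

Suppose that $P^\circ$ contains no major vertex.
Then it is covered by the open stars of the minor vertices.
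No three of them meet, and two that meet have centers of different types.
Each of these stars lies in a flower and has trivial stabilizer in $H$.
So, Proposition \ref{prop5_2} applies to the polygons $P\cap\St(y)$, where $y$ ranges over the minor vertices of $P$.

Suppose that $P^\circ$ contains a major vertex $v$, and let $Q$ be the flower of $v$.
It suffices to show that $P\subset Q$, since then $P$ is compact and $H$ is trivial.
If this is not the case, then there are adjacent chambers $C,C'$ of $P$ with $C\subset Q$ and $C'\not\subset Q$.
Let $y$ be a vertex of $C$ on the circuit around $v$, and let $y'$ be the other minor vertex of $C$.
Since $C'\not\subset Q$, the edge $C\cap C'$ is opposite to $y$, and $y'$ is not on the circuit.
In particular $y$ has degree at least $3$.
Let $\sigma$ be the strip of the zigzag which contains the two edges of the circuit at $y$.
Then $v$ and $y'$ lie on different components of $\partial\sigma$.
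The only chambers of $\sigma$ at $y'$ are the two that contain $[y,y']$, hence $C'\not\subset\sigma$.
So, $P$ contains points outside $\sigma$ near $y'$ and also near $v$, which contradicts the hypothesis.
This completes the proof of Claim 1.

Each edge of $\GG$ lies in finitely many zigzags.
Hence there are finitely many $\Lambda$-orbits of zigzags, and the stabilizer in $\Lambda$ of a zigzag is an infinite cyclic group of translations, which acts cocompactly on the strip and preserves its sides.
By Theorem \ref{thm3_3}\,(1) there is a finite index normal subgroup $\Lambda_0$ of $\Lambda$ such that two distinct strips in the same $\Lambda_0$-orbit are disjoint.
Let $\ZZ_1,\dots,\ZZ_n$ be the $\Lambda_0$-orbits of strips.
We prove the following statement by descending induction on $k\in\{0,\dots,n\}$.

\begin{itemize}
\item[$(*_k)$]
If $(P,H)$ is an admissible pair, $H\subset\Lambda_0$, and $P$ is contained in a side of each strip of $\ZZ_1\cup\dots\cup\ZZ_k$, then $G(P,H)$ is unitarizable.
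\end{itemize}

The statement $(*_n)$ follows from Claim 1.
Assume $(*_k)$, and let $(P,H)$ be as in $(*_{k-1})$.
For each component $O$ of the complement in $\HH$ of the zigzags of $\ZZ_k$, let $R_O$ be the union of $O$ with the strips of the zigzags that bound $O$.
The strips of $\ZZ_k$ are disjoint, so $R_O$ is the intersection of the sides containing $O$ of these strips, and it is admissible.
Each point of $\HH$ lies in one or two of the $R_O^\circ$, and two of them overlap only along a strip, whose sides are not exchanged by $\Lambda$.
The sets $P\cap R_O$ which contain a chamber are admissible polygons contained in a side of each strip of $\ZZ_1\cup\dots\cup\ZZ_k$.
By $(*_k)$ and Proposition \ref{prop5_2} it follows that $G(P,H)$ is unitarizable.

Finally, by $(*_0)$, the group $G(\HH,\Lambda_0)$ is unitarizable.
It has finite index in $A$, hence $A$ is unitarizable.
\end{proof}

\begin{corl}\label{corl5_3}
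All but finitely many Artin groups on three generators are linear over $\C$.
\end{corl}

\begin{rem}
The inequality $m\ge12$ is used twice: to place the auxiliary walls in the proof of Theorem \ref{thm3_2}, and to cut the flower in the proof of Theorem \ref{thm4_2}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Allco1}
D. Allcock, \emph{Braid pictures for Artin groups}, Trans. Amer. Math. Soc. 354 (2002), 3455--3474.

\bibitem{Bigel1}
S. Bigelow, \emph{Braid groups are linear}, J. Amer. Math. Soc. 14 (2001), 471--486.

\bibitem{BriHae1}
M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, Berlin, 1999.

\bibitem{ChaPar1}
R. Charney, L. Paris, \emph{Convexity of parabolic subgroups in Artin groups}, Bull. Lond. Math. Soc. 46 (2014), 1248--1255.

\bibitem{CohWal1}
A. Cohen, D. Wales, \emph{Linearity of Artin groups of finite type}, Israel J. Math. 131 (2002), 101--123.

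\bibitem{Digne1}
F. Digne, \emph{On the linearity of Artin braid groups}, J. Algebra 268 (2003), 39--57.

\bibitem{DouTso1}
S. Douba, K. Tsouvalas, \emph{Matrix entries, unipotents, and linearity of amalgams}, arXiv:2603.23969.

\bibitem{HagWis1}
F. Haglund, D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

\bibitem{HuJaPr1}
J. Huang, K. Jankiewicz, P. Przytycki, \emph{Cocompactly cubulated 2-dimensional Artin groups}, Comment. Math. Helv. 91 (2016), 519--542.

\bibitem{Humph1}
S. Humphries, \emph{On representations of Artin groups and the Tits conjecture}, J. Algebra 169 (1994), 847--862.

\bibitem{Janki1}
K. Jankiewicz, \emph{Residual finiteness of certain 2-dimensional Artin groups}, Adv. Math. 405 (2022).

\bibitem{Janki2}
K. Jankiewicz, \emph{Splittings of triangle Artin groups}, Groups Geom. Dyn. 18 (2024).

\bibitem{Kramm1}
D. Krammer, \emph{Braid groups are linear}, Ann. of Math. (2) 155 (2002), 131--156.

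\bibitem{Lek1}
H. van der Lek, \emph{The homotopy type of complex hyperplane complements}, Ph.D. thesis, Nijmegen, 1983.

\bibitem{LonRei1}
D. Long, A. Reid, \emph{Subgroup separability and virtual retractions of groups}, Topology 47 (2008), 137--159.

\bibitem{Salve1}
M. Salvetti, \emph{Topology of the complement of real hyperplanes in $\C^N$}, Invent. Math. 88 (1987), 603--618.

\bibitem{Scott1}
P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. (2) 17 (1978), 555--565; correction, 32 (1985), 217--220.

\bibitem{Shale1}
P. Shalen, \emph{Linear representations of certain amalgamated products}, J. Pure Appl. Algebra 15 (1979), 187--197.

\bibitem{WuYe1}
X. Wu, S. Ye, \emph{Splittings and poly-freeness of triangle Artin groups}, preprint, 2023.

\end{thebibliography}

\end{document}
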